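# A converse to Aronson's theorem for degenerate parabolic operators with lower-order terms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe all semigroups on $L^2(\mathbb R^n,\omega\,dx)$, $\omega\in A_2$, whose kernels satisfy two-sided Gaussian bounds at all times. Neither symmetry nor a differential equation is assumed. Up to multiplication by functions bounded above and below, the generator is an elliptic operator in divergence form plus a divergence-free drift in a weighted version of $BMO^{-1}$, and every such operator occurs. This gives a necessary and sufficient condition on real, time-independent, unbounded lower-order terms for Gaussian bounds to hold. For divergence-free drifts, the $BMO^{-1}$ condition, known to be sufficient when $\omega=1$, is therefore necessary. It is already forced by $L^2$ off-diagonal estimates. The main step uses the $T(b)$ argument of the Kato problem to prove that a form is bounded.

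## 1. Introduction

This paper determines when the fundamental solution of $\partial_t+\mathcal B$ has two-sided Gaussian bounds, where

$$\mathcal Bu=-\omega^{-1}\operatorname{div}(A\nabla u)-\omega^{-1}\operatorname{div}(\omega\,a u)+b\cdot\nabla u+cu \tag{1.1}$$

acts on $\mathbb R^n$, $n\ge1$. The weight $\omega$ belongs to $A_2$, and $\omega^{-1}A$ is bounded and uniformly elliptic. Put $V(x,r)=\omega(B(x,r))$. For a kernel $p_t$ with respect to $d\omega=\omega\,dx$, the bounds in question are

$$\frac{e^{-K|x-y|^2/t}}{K\,V(x,\sqrt t)}\le p_t(x,y)\le \frac{K\,e^{-|x-y|^2/(Kt)}}{V(x,\sqrt t)}\qquad\text{for all }t>0\text{ and a.e. }(x,y). \tag{G}$$

Our starting point is the work of Baadi [B1]. He constructs a fundamental solution when $a,b,c$ lie in critical Lebesgue or Lorentz spaces and $\omega$ also satisfies a reverse Hölder condition. He proves $L^2$ off-diagonal estimates for it, and obtains Gaussian upper bounds conditionally on Moser's local estimates. For complex coefficients these local estimates can fail in every dimension [Mo, AEK]. For real coefficients, three questions remain.

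- Exactly which lower-order terms are compatible with (G)?
- Is anything beyond $A_2$ needed from the weight?
- Can a semigroup satisfy (G) without coming from an operator in divergence form?

We answer them for time-independent operators, after recalling what is known.

Consider first $\omega=1$. Without lower-order terms, (G) is Aronson's theorem [A], which rests on Nash's work [N]; see also [FS]. Many sufficient conditions on the lower-order terms have been found since, for instance in [Z, KS]. For divergence-free drifts, Osada [O] proved (G) when $b$ is the divergence of a bounded matrix. Seregin, Silvestre, Šverák and Zlatoš [SSSZ] proved the Harnack inequality for $b\in L^\infty_t(BMO^{-1})$, and Qian and Xi [QX] proved Gaussian bounds in that class. Maz'ya and Verbitsky [MV] showed that $BMO^{-1}$ characterizes boundedness of the associated form. This explains why energy methods stop at $BMO^{-1}$, but leaves open whether (G) can hold beyond it.

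In the weighted case, Gaussian bounds without lower-order terms are proved in [CR1, AN, B2]. Ishige [I] obtains Harnack inequalities with some unbounded lower-order terms under a further condition on the weight.

Converse results are known for *symmetric* semigroups. There, (G) is equivalent to volume doubling and a Poincaré inequality [Gr, SC, St], and it determines the domain of the Dirichlet form [GHL]. In the non-symmetric theory [LS], control of the skew part of the form is a hypothesis. We show that boundedness of this part is a consequence of (G).

To state the results, let $\|\cdot\|$ denote the norm of $L^2_\omega=L^2(\mathbb R^n,d\omega)$. All functions are real.

**Definition 1.1.** A distribution $J=(J_1,\dots,J_n)$ belongs to $BMO^{-1}_\omega$ if there is $N<\infty$ such that

$$|\langle J_k,\varphi\rangle|\le N\,\omega(B)^{1/2}\|\nabla\varphi\| \tag{1.2}$$

for all $k$, all balls $B$ and all $\varphi\in\mathcal D(B)$. The least such $N$ is denoted by $\|J\|_*$.

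For $\omega=1$ this is the space of Koch and Tataru [KT]. Its divergence-free elements are the divergences of antisymmetric matrices with entries in $BMO$; see [MV].

**Theorem 1.2.** *Let $\omega\in A_2$, and let $T_t=e^{-t\mathcal L}$ be a strongly continuous semigroup on $L^2_\omega$. The following are equivalent.*

1. *$T_t$ has a kernel satisfying (G) for some $K$.*
2. *There are functions $h,h^*$, a symmetric matrix field $\sigma$, a divergence-free $J\in BMO^{-1}_\omega$ and a constant $\Lambda$ such that*

$$\Lambda^{-1}\le h,h^*\le\Lambda,\qquad \Lambda^{-1}\omega I\le\sigma\le\Lambda\omega I,\qquad\|J\|_*\le\Lambda, \tag{1.3}$$

$$\mathcal L(hu)=\frac1{h^*\omega}\big(-\operatorname{div}(\sigma\nabla u)+J\cdot\nabla u\big). \tag{1.4}$$

*Each of $K,\Lambda$ can be bounded in terms of the other, $n$ and $[\omega]_{A_2}$.*

The meaning of (1.4) is as follows. By Lemma 2.3 below, the form

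$$\mathfrak a(u,v)=\int\sigma\nabla u\cdot\nabla v\,dx+\langle J,v\nabla u\rangle \tag{1.5}$$

extends from test functions to $H^1_\omega$. If $L$ is the associated operator on $L^2(hh^*d\omega)$, then $\mathcal L=hLh^{-1}$.

We return to (1.1), with real, time-independent coefficients. We assume only the local integrability needed to write the equation:

$$a,b\in L^2_{\omega,\mathrm{loc}},\qquad c\in L^1_{\omega,\mathrm{loc}}.$$

A semigroup $e^{-t\mathcal L}$ satisfying (G) is called a *Gaussian fundamental solution* for $\partial_t+\mathcal B$ if it has the following property. For $\lambda>0$ and $f\in L^2_\omega\cap L^\infty$, the bounded function $u=(\lambda+\mathcal L)^{-1}f$ lies in $H^1_{\omega,\mathrm{loc}}$ and solves $\lambda u+\mathcal Bu=f$ weakly, and the same holds for $\mathcal L^*$ and $\mathcal B^*$.

**Theorem 1.3.** *The operator $\partial_t+\mathcal B$ has a Gaussian fundamental solution if and only if there are weak solutions $h,h^*\in H^1_{\omega,\mathrm{loc}}$ of $\mathcal Bh=0$ and $\mathcal B^*h^*=0$, bounded above and below by positive constants, such that*

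$$j:=hA^T\nabla h^*-h^*A\nabla h+hh^*\omega\,(b-a)\in BMO^{-1}_\omega. \tag{1.6}$$

*In that case the Gaussian fundamental solution is unique, and every bounded weak solution of $\mathcal Bu=0$ (respectively $\mathcal B^*u=0$) is a multiple of $h$ (respectively $h^*$).*

*In particular, if $a=0$, $c=0$ and $\operatorname{div}(\omega b)=0$, a Gaussian fundamental solution exists if and only if $\omega b\in BMO^{-1}_\omega$.*

For divergence-free drifts, much less than (G) forces this condition. We state this as an a priori estimate.

**Theorem 1.4.** *Let $a=0$, $c=0$, and let $b$ be bounded with $\operatorname{div}(\omega b)=0$. The following are equivalent.*

1. *$\omega b\in BMO^{-1}_\omega$.*
2. *The kernel $p_t$ of $e^{-t\mathcal B}$ exists and satisfies (G).*
3. *For some $K$, $\|1_Fe^{-t\mathcal B}1_E\|_{L^2_\omega\to L^2_\omega}\le Ke^{-d(E,F)/(K\sqrt t)}$ for all $t>0$ and all measurable $E,F$.*

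*If $\omega=1$, they are also equivalent to 4 below, and, if moreover $n\ge3$, to 5.*

4. *For some $K$, $\int p_t(x,y)|x-y|\,dy\le K\sqrt t$ for all $x$ and $t>0$.*
5. *The Green function $\int_0^\infty p_t(x,y)\,dt$ is comparable to $|x-y|^{2-n}$.*

*The constants depend only on one another, on $n$, $[\omega]_{A_2}$ and the ellipticity constants. They do not depend on $\|b\|_\infty$.*

A few comments are in order. First, to our knowledge the necessity statements are new even for $\omega=1$ and $A=I$. Second, condition 1 of Theorem 1.4 is linear in $b$ and does not involve $A$. Hence Gaussian bounds survive a change of $A$, and they pass to sums and multiples of divergence-free drifts. Third, the results concern time-independent operators and bounds valid for all $t>0$. The necessity statement is false for time-dependent drifts (Remark 6.3), and we do not treat bounds on a finite time interval.

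The heart of the paper is Section 3. It follows the $T(b)$ scheme of Auscher, Hofmann, Lacey, McIntosh and Tchamitchian [AHLMT], adapted to $A_2$ weights by Cruz-Uribe and Rios [CR2] and to $BMO$ antisymmetric parts by Escauriaza and Hofmann [EH]. Those papers start from a bounded form. Our observation is that off-diagonal estimates and conservation of mass can replace that hypothesis, and that the resulting square function estimates then imply it.

Section 2 collects tools. Section 4 identifies the generator. Section 5 proves sufficiency by the methods of Moser, Davies and Nash. Section 6 treats lower-order terms.

**Notation.**

- ♦ $\mathcal D=C_c^\infty(\mathbb R^n)$, and $\langle\cdot,\cdot\rangle$ is the usual distributional pairing.
- ♦ $\|f\|_E$ is the norm in $L^2(E,d\omega)$. The inner product of $L^2(\mu)$ is $(\cdot,\cdot)_\mu$.
- ♦ $(g)_Q$ is the Lebesgue average of $g$ on a cube $Q$ of side length $\ell(Q)$.
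- ♦ $\mathcal Q_t$ is the family of dyadic cubes with $t\le\ell(Q)<2t$. We set $E_tg=(g)_Q$ on $Q\in\mathcal Q_t$.
- ♦ For a convolution kernel $\psi$, $\psi_t=t^{-n}\psi(\cdot/t)$.
- ♦ Unless stated otherwise, the constants $C,c_0$ and those implicit in $\lesssim$ are *structural*: they depend only on $n$, $[\omega]_{A_2}$ and the constants in the hypotheses.

## 2. Basic assumptions and preliminaries

### 2.1. The weight

We use the following classical facts; see [GR, FKS]. The weight $\omega^{-1}$ also belongs to $A_2$.

**(W1)** For measurable $E\subset Q$, $(|E|/|Q|)^2\lesssim\omega(E)/\omega(Q)$. There is $\kappa\in(0,1]$ such that

$$\frac1{|Q|}\int_E|g|\,dx\lesssim\Big(\frac{|E|}{|Q|}\Big)^{\kappa}\omega(Q)^{-1/2}\|g\|_Q. \tag{2.1}$$

This follows from the Cauchy–Schwarz inequality and the $A_\infty$ property of $\omega^{-1}$.

**(W2)** If $\psi\in\mathcal D$ has mean zero, then $\int_0^\infty\|\psi_t*g\|^2\frac{dt}t\le C_\psi\|g\|^2$.

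**(W3)** Let $m$ be a measure on $\mathbb R^n\times(0,\infty)$ with $m(Q\times(0,\ell(Q)])\le N\omega(Q)$ for all dyadic cubes $Q$. If $|F(x,t)|\lesssim t^{-n}\int_{B(x,Ct)}|g|\,dy$, then $\int|F|^2dm\lesssim N\|g\|^2$. This is Carleson's lemma combined with the maximal theorem on $L^2_\omega$.

**(W4)** The scale-invariant Poincaré and Sobolev inequalities hold on balls and cubes for the measure $d\omega$.

The space $\mathcal D$ is dense in $H^1_\omega$. By truncation and mollification, a bounded $u\in H^1_\omega$ is the limit, in $H^1_\omega$ and a.e., of a uniformly bounded sequence in $\mathcal D$. If $u$ has compact support, the supports can be kept in a fixed ball. We use this to extend identities from test functions without further mention. In particular, (1.2) defines $\langle J_k,\varphi\rangle$ for compactly supported $\varphi\in H^1_\omega$.

Fix a radial $\varphi\in\mathcal D(B(0,1))$ of integral one.

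### 2.2. Approximation by affine functions

**Lemma 2.1.** *For $g\in H^1_\omega$, a cube $Q$ and $0<\varepsilon\le1$,*

$$\omega(Q)^{1/2}|(\nabla g)_Q|\lesssim\varepsilon^\kappa\|\nabla g\|_Q+(\varepsilon\ell(Q))^{-1}\|g\|_Q.$$

*Proof.* Choose $\chi\in\mathcal D(Q)$ with $0\le\chi\le1$, $|Q\cap\{\chi\ne1\}|\lesssim\varepsilon|Q|$ and $|\nabla\chi|\lesssim(\varepsilon\ell(Q))^{-1}$. Write $\int_Q\nabla g=\int_Q(1-\chi)\nabla g-\int_Qg\nabla\chi$ and apply (2.1). ∎

Let $\Pi_Qf$ be the affine function with gradient $(\nabla f)_Q$ and the same $\omega$-average on $Q$ as $f$. The next lemma is a weighted form of Dorronsoro's estimate [Do].

**Lemma 2.2.** *There is $m_0=m_0(n)$ such that, for $f\in H^1_\omega$ and $k\ge0$,*

$$\int_0^\infty\sum_{Q\in\mathcal Q_t}\|f-\Pi_Qf\|_{2^kQ}^2\,\frac{dt}{t^3}\lesssim2^{m_0k}\|\nabla f\|^2.$$

*Proof.* Put $f_t=\varphi_t*f$ and $\Psi_sf=-s\partial_sf_s$. Both $s^{-1}\Psi_sf$ and $\nabla\Psi_sf$ are convolutions of $\nabla f$ with dilates of mean-zero test functions. By (W2), the function $\alpha(s)=s^{-1}\|\Psi_sf\|+\|\nabla\Psi_sf\|$ satisfies $\int_0^\infty\alpha(s)^2\frac{ds}s\lesssim\|\nabla f\|^2$.

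We have $f-f_t=\int_0^t\Psi_sf\,\frac{ds}s$. Lemma 2.1 with $\varepsilon=(s/t)^{1/2}$ therefore gives

$$t^{-1}\|f-f_t\|+\|E_t\nabla(f-f_t)\|\lesssim\int_0^t(s/t)^{\kappa/2}\alpha(s)\frac{ds}s.$$

By Hardy's inequality, the left side has norm $\lesssim\|\nabla f\|$ in $L^2(dt/t)$. By (W2), so does $t\|\nabla^2f_t\|$.

Now apply Poincaré's inequality on $2^kQ$ to $f_t-\Pi_Qf_t$ and then to $\nabla f_t$. Passing between averages on $Q$ and on $2^kQ$ costs a power of $2^k$, by (W1). For $Q\in\mathcal Q_t$ we obtain

$$\|f-\Pi_Qf\|_{2^kQ}\lesssim2^{C(n)k}\Big(\|f-f_t\|_{2^kQ}+t\|E_t\nabla(f-f_t)\|_Q+t^2\|\nabla^2f_t\|_{2^kQ}\Big).$$

The cubes $2^kQ$ have overlap $\lesssim2^{nk}$. Squaring, summing and integrating gives the result. ∎

### 2.3. Bilinear estimates for $BMO^{-1}_\omega$

For $\omega=1$, estimates of the following kind go back to [CLMS, MV].

**Lemma 2.3.** *Let $J\in BMO^{-1}_\omega$ and $f,g\in\mathcal D$. Then*

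$$|\langle J_k,fg\rangle|\lesssim\|J\|_*\big(\|f\|\|\nabla g\|+\|\nabla f\|\|g\|\big). \tag{2.2}$$

*If $\operatorname{div}J=0$, then also*

$$|\langle J,g\nabla f\rangle|\lesssim\|J\|_*\|\nabla f\|\|\nabla g\|. \tag{2.3}$$

*Proof.* Let $\|J\|_*=1$. Set $\tilde\varphi(x)=\int_{|x|}^\infty r\varphi(r)\,dr$, so that $\tilde\varphi\in\mathcal D$ and $t\partial_t\varphi_t=t^2\Delta\tilde\varphi_t$. A subscript $t$ denotes convolution with $\varphi_t$, a tilde convolution with $\tilde\varphi_t$, and $\sharp$ either one.

Let $B$ be a ball of radius $r$. By (1.2) and the Hahn–Banach theorem, $J_k=\operatorname{div}F$ on $2B$ with $\int_{2B}|F|^2\omega^{-1}\le\omega(2B)$. By (W2) for $\omega^{-1}$,

$$\int_0^r\int_B|tJ^\sharp|^2\omega^{-1}\,dx\,\frac{dt}t\lesssim\omega(B).$$

The Cauchy–Schwarz inequality, (W2) and (W3) then give, for all $u,v\in\mathcal D$,

$$\int_0^\infty\!\!\int|tJ^\sharp|\,|u^\sharp|\,|t\nabla v^\sharp|\,dx\,\frac{dt}t\lesssim\|u\|\|v\|. \tag{2.4}$$

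Let $I(t)=\int(J_k)_tf_tg_t\,dx$, so that $I(0+)=\langle J_k,fg\rangle$. By (1.2), $|J_t(x)|\lesssim t^{-n-1}V(x,t)$, which is $O(t^{n-1})$ on the support of $f_t$ as $t\to\infty$. Hence $I(\infty)=0$. Moreover,

$$tI'(t)=t^2\int\Big(\tilde J_k\,\Delta(f_tg_t)+(J_k)_t\big(g_t\Delta\tilde f+f_t\Delta\tilde g\big)\Big)dx.$$

The integrand, including the factor $t^2$, is controlled by terms of the form

$$|tJ^\sharp|\big(|f^\sharp||t\nabla^2g^\sharp|+|g^\sharp||t\nabla^2f^\sharp|+|\nabla f^\sharp||t\nabla g^\sharp|\big).$$

Thus (2.4) proves (2.2).

For (2.3), repeat the computation with $I(t)=\int J_t\cdot g_t\nabla f_t\,dx$. The terms in which $g$ is not differentiated have the form $\int J^\sharp\cdot g_t\nabla\Delta f^\sharp$. Since $\operatorname{div}J^\sharp=0$, they equal $-\int J^\sharp\cdot\nabla g_t\,\Delta f^\sharp$. All terms are now controlled by

$$|tJ^\sharp|\big(|\nabla f^\sharp||t\nabla^2g^\sharp|+|\nabla g^\sharp||t\nabla^2f^\sharp|\big),$$

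and (2.4) applies again. ∎

## 3. From off-diagonal estimates to boundedness of the form

### 3.1. Setup

Let $d\mu=\rho\,d\omega$ with $\Lambda^{-1}\le\rho\le\Lambda$. Let $P_t=e^{-tL}$ be a strongly continuous semigroup of positivity-preserving contractions on $L^2(\mu)$. We assume the following.

- **(H1)** $P_t1=P_t^*1=1$.
- **(H2)** $\|1_FP_t1_E\|_{2\to2}\le\Lambda e^{-d(E,F)/(\Lambda\sqrt t)}$ for all $t>0$ and all measurable $E,F$.
- **(H3)** $D(L)\subset H^1_\omega$ and $\|\nabla f\|^2\le\Lambda(Lf,f)_\mu$ on $D(L)$. The same holds for $L^*$.

No upper bound for $(Lf,g)_\mu$ is assumed. The hypotheses are invariant under taking adjoints.

**Proposition 3.1.** *Under these assumptions, $D(L)$ is dense in $H^1_\omega$ and*

$$|(Lf,g)_\mu|\lesssim\|\nabla f\|\|\nabla g\|,\qquad f\in D(L),\ g\in H^1_\omega. \tag{3.1}$$

*The operator associated with the continuous extension $\mathfrak a$ of this form is $L$. For $f,g\in\mathcal D$,*

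$$\mathfrak a(f,g)=\lim_{s\to0}s^{-1}(f-P_sf,g)_\mu. \tag{3.2}$$

The rest of this section proves the proposition. By (H2), $P_t$ acts on functions whose $L^2_\omega$ norms on balls grow polynomially. For each $N$,

$$\|P_{t^2}g\|_Q\le C_N\sum_{k\ge0}2^{-Nk}\|g\|_{2^kQ},\qquad Q\in\mathcal Q_t. \tag{3.3}$$

By positivity there is a measure $\pi_s$ on $\mathbb R^n\times\mathbb R^n$ such that $\iint g(x)f(y)\,d\pi_s=(P_sf,g)_\mu$. By (H1), both of its marginals equal $\mu$. Jensen's inequality and expansion of the square give

$$\|f-P_sf\|_{L^2(\mu)}^2\le\iint|f(x)-f(y)|^2d\pi_s=2(f-P_sf,f)_\mu. \tag{3.4}$$

### 3.2. Test functions

**Lemma 3.2.** *Let $\phi$ be $1$-Lipschitz and supported in a cube $Q$, and let $0<s\le\ell(Q)^2$. Then $\phi^s=\frac1s\int_0^sP_r\phi\,dr$ belongs to $D(L)$ and*

$$s^{-1/2}\|\phi^s-\phi\|+\|\nabla\phi^s\|+s^{1/2}\|L\phi^s\|\lesssim\omega(Q)^{1/2}.$$

*Proof.* Let $0<r\le s$ and $Q'\in\mathcal Q_{\sqrt r}$, with center $x'$. Apply (3.3) to $g=|\cdot-x'|^2$, for both $P$ and $P^*$. This shows that the integral of $|x-y|^2$ against $\pi_r$ over $\{x\in Q'\text{ or }y\in Q'\}$ is $\lesssim r\,\omega(Q')$. Covering $Q$ by such cubes gives

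$$\iint|\phi(x)-\phi(y)|^2d\pi_r\lesssim r\,\omega(Q).$$

Since $L\phi^s=s^{-1}(\phi-P_s\phi)$, (3.4) bounds the first and third terms of the lemma. Finally, by (H3) and (3.4),

$$\|\nabla\phi^s\|^2\lesssim(L\phi^s,\phi^s)_\mu=s^{-1}(\phi-P_s\phi,\phi)_\mu+(L\phi^s,\phi^s-\phi)_\mu\lesssim\omega(Q).\qquad∎$$

### 3.3. The square function estimate

Set $\Theta_t=t^{-1}(1-P_{t^2})$ and $\gamma_t=(\Theta_tx_1,\dots,\Theta_tx_n)$. Since $\Theta_t1=0$, on each $Q\in\mathcal Q_t$ we have

$$\Theta_tf-\gamma_t\cdot E_t\nabla f=\Theta_t(f-\Pi_Qf).$$

Lemma 2.2 and (3.3), with $N$ large, yield

$$\int_0^\infty\|\Theta_tf-\gamma_t\cdot E_t\nabla f\|^2\frac{dt}t\lesssim\|\nabla f\|^2,\qquad f\in H^1_\omega. \tag{3.5}$$

**Lemma 3.3.** *For every dyadic cube $Q_0$,*

$$\int_0^{\ell(Q_0)}\|\gamma_t\|_{Q_0}^2\frac{dt}t\lesssim\omega(Q_0).$$

*Proof.* For each dyadic cube $Q$, define

$$G_Q=\int_{\ell(Q)/2}^{\ell(Q)}\int_Q\gamma_t\otimes\gamma_t\,d\omega\,\frac{dt}t,\qquad\alpha_Q=\operatorname{tr}G_Q.$$

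These are finite by (3.3). We must bound $\sum_{Q\subset Q_0}\alpha_Q$. Let $e_Q$ be a unit eigenvector for the largest eigenvalue of $G_Q$. Then

$$\alpha_Q(e_Q\cdot\xi)^2\le n\,G_Q\xi\cdot\xi\qquad\text{for all }\xi\in\mathbb R^n. \tag{3.6}$$

*Step 1: the test function.* Fix a unit vector $w$, and write $\ell=\ell(Q_0)$. Choose $\phi$ supported in $3Q_0$, with Lipschitz constant $\lesssim1$ and $\nabla\phi=w$ on $Q_0$. Put $f=\phi^s$ with $s=(\delta\ell)^2$, where $0<\delta<1$. By Lemma 3.2,

$$\|\nabla f\|\lesssim\omega(Q_0)^{1/2},\qquad\|f-\phi\|\lesssim\delta\ell\,\omega(Q_0)^{1/2},\qquad\|Lf\|\lesssim(\delta\ell)^{-1}\omega(Q_0)^{1/2},$$

with constants independent of $\delta$.

Lemma 2.1 with $\varepsilon=\sqrt\delta$ gives $|(\nabla f)_{Q_0}-w|\lesssim\delta^{\kappa/2}$. Fix a structural $\delta$ for which $(\nabla f)_{Q_0}\cdot w\ge3/4$. Since $\|\Theta_tf\|\lesssim t\|Lf\|$, (3.5) gives

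$$\int_0^\ell\|\gamma_t\cdot E_t\nabla f\|^2\frac{dt}t\lesssim\omega(Q_0). \tag{3.7}$$

*Step 2: the stopping time.* By (2.1), there is a structural $C_1$ such that $\int_E|\nabla f|\,dx\le C_1(|E|/|Q_0|)^\kappa|Q_0|$ for all $E\subset Q_0$.

Let $U_1$ be the union of the dyadic cubes $Q\subset Q_0$ with $(\nabla f)_Q\cdot w<1/2$. Splitting $\int_{Q_0}\nabla f\cdot w$ over the maximal such cubes and their complement gives

$$\tfrac34\le\tfrac12+C_1\big(|Q_0\setminus U_1|/|Q_0|\big)^\kappa.$$

Hence $|Q_0\setminus U_1|\ge2\beta|Q_0|$ for a structural $\beta>0$.

Let $U_2$ be the union of the dyadic cubes $Q\subset Q_0$ with $(|\nabla f|)_Q>N_0:=C_1/\beta$. Then $|U_2|\le\beta|Q_0|$.

Call the maximal cubes among these two families *stopping cubes*. They are disjoint proper subcubes of $Q_0$. By (W1), their total $\omega$-measure is at most $(1-\beta')\omega(Q_0)$ for a structural $\beta'>0$.

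*Step 3: summation.* Let $\mathcal C_w$ be the family of dyadic cubes with $|e_Q-w|\le1/(4N_0)$. Suppose $Q\in\mathcal C_w$ lies in $Q_0$ but in no stopping cube. Then $e_Q\cdot(\nabla f)_Q\ge1/4$. By (3.6) and (3.7), the sum of $\alpha_Q$ over these cubes is $\lesssim\omega(Q_0)$.

Repeat the construction, with the same $w$, inside each stopping cube. Every dyadic subcube of $Q_0$ is accounted for after finitely many repetitions. Thus

$$\sum_{Q\in\mathcal C_w,\ Q\subset Q_0}\alpha_Q\lesssim\sum_{k\ge0}(1-\beta')^k\omega(Q_0)\lesssim\omega(Q_0).$$

A structural number of families $\mathcal C_w$ covers all dyadic cubes. ∎

Lemma 3.3, (W3) and (3.5), applied to both $P$ and $P^*$, give

$$\int_0^\infty\big(\|f-P_sf\|^2+\|f-P_s^*f\|^2\big)\frac{ds}{s^2}\lesssim\|\nabla f\|^2,\qquad f\in H^1_\omega. \tag{3.8}$$

### 3.4. Proof of Proposition 3.1

Let $f\in D(L)$ and $g\in H^1_\omega$. The identity $(1-P_s)^2=2(1-P_s)-(1-P_{2s})$ gives

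$$\int_\varepsilon^\infty(f-P_sf,\,g-P_s^*g)_\mu\frac{ds}{s^2}=2\int_\varepsilon^{2\varepsilon}(f-P_sf,g)_\mu\frac{ds}{s^2}.$$

As $\varepsilon\to0$, the right side tends to $2\log2\,(Lf,g)_\mu$. By (3.8), the left side is $\lesssim\|\nabla f\|\|\nabla g\|$ in absolute value. This proves (3.1).

For $\phi\in\mathcal D$, Lemma 3.2 shows that $\phi^s\to\phi$ weakly in $H^1_\omega$ as $s\to0$. The subspace $D(L)$ is therefore weakly dense, hence dense. The extension $\mathfrak a$ satisfies $\mathfrak a(f,f)\gtrsim\|\nabla f\|^2$.

The operator $L'$ associated with $\mathfrak a$ extends $L$. Since $1+L$ is onto and $1+L'$ is injective, $L'=L$. Finally,

$$s^{-1}(\phi-P_s\phi,g)_\mu=\mathfrak a(\phi^s,g)\to\mathfrak a(\phi,g),$$

which is (3.2). ∎

## 4. The generator of a semigroup with Gaussian bounds

We prove the implication 1 ⇒ 2 in Theorem 1.2.

### 4.1. Reduction to a Markov semigroup

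By (G) and doubling, $T_t1$ and $T_t^*1$ lie between two positive structural constants. The operators $T_t$ commute and are weak-$*$ continuous on $L^\infty$. They preserve the weak-$*$ closed convex hull of $\{T_s1:s>0\}$, which is compact. The Markov–Kakutani theorem gives $h$ in this set with $T_th=h$ for all $t$. In the same way we obtain $h^*$ with $T_t^*h^*=h^*$.

We make the classical Doob transform

$$d\mu=hh^*d\omega,\qquad P_tf=h^{-1}T_t(hf).$$

The kernel of $P_t$ with respect to $\mu$ is

$$q_t(x,y)=\frac{p_t(x,y)}{h(x)h^*(y)}.$$

It satisfies (G) with a different constant, and it has $\mu$-integral one in each variable. Thus $P_t$ is a contraction semigroup satisfying (H1). Schur's test gives (H2). Its generator is $-L$, where $L=h^{-1}\mathcal Lh$.

To check (H3), note that $\nabla(\varphi_r*f)(x)=\int\nabla\varphi_r(x-y)(f(y)-f(x))\,dy$. By (2.1),

$$|\nabla(\varphi_r*f)(x)|^2\lesssim\frac1{r^2V(x,r)}\int_{B(x,r)}|f(y)-f(x)|^2d\omega(y).$$

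The lower bound in (G) and (3.4) now give

$$\|\nabla(\varphi_{\sqrt s}*f)\|^2\lesssim s^{-1}(f-P_sf,f)_\mu.$$

For $f\in D(L)$, letting $s\to0$ proves (H3). The same argument applies to $L^*$. Proposition 3.1 therefore provides a bounded form $\mathfrak a$ whose operator is $L$.

### 4.2. Identification of the coefficients

Define

$$\beta_s(x)=\frac1s\int q_s(x,y)(y-x)\,d\mu(y),\qquad S_s(x)=\frac1{2s}\int q_s(x,y)\,(y-x)\otimes(y-x)\,d\mu(y).$$

The upper bound in (G) gives $S_s\lesssim I$. For a unit vector $\xi$, the lower bound on the ball $B(x+\frac12\sqrt s\,\xi,\frac14\sqrt s)$ gives $S_s(x)\xi\cdot\xi\gtrsim1$. Choose $s_k\to0$ such that $S_{s_k}\to S$ weak-$*$ in $L^\infty$, and put $\sigma=hh^*\omega S$.

For $f\in\mathcal D$, Taylor's formula gives, uniformly in $x$,

$$s^{-1}(P_sf-f)=\beta_s\cdot\nabla f+S_s:\nabla^2f+O(\sqrt s). \tag{4.1}$$

Given $g\in\mathcal D$, take $f=x_i$ near its support. Then (3.2) and (4.1) show that $\int(\beta_s)_i\,g\,d\mu$ converges as $s\to0$. Hence $\beta_shh^*\omega$ converges to a distribution $\beta$. For arbitrary $f,g\in\mathcal D$, we obtain

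$$\mathfrak a(f,g)=-\langle\beta,g\nabla f\rangle-\int g\,\sigma:\nabla^2f\,dx=\int\sigma\nabla f\cdot\nabla g\,dx+\langle J,g\nabla f\rangle,$$

where $J=\operatorname{div}\sigma-\beta$.

If $g=1$ near the support of $f$, then (H1) and (G) give

$$(f-P_sf,g)_\mu=(P_sf,1-g)_\mu=o(s).$$

So $\langle J,\nabla f\rangle=0$, that is, $\operatorname{div}J=0$.

Finally, let $g\in\mathcal D(B)$. Choose $f\in\mathcal D(2B)$ with $\nabla f=e_k$ on $B$ and $|\nabla f|\lesssim1$. By (3.1),

$$|\langle J_k,g\rangle|\lesssim\|\nabla f\|\|\nabla g\|\lesssim\omega(B)^{1/2}\|\nabla g\|. \tag{4.2}$$

This proves (1.3) and (1.4). ∎

## 5. Bounds for the fundamental solution

We prove the implication 2 ⇒ 1 in Theorem 1.2. For $\omega=h=h^*=1$, this is the time-independent case of [QX].

Let $d\mu=hh^*d\omega$. By (2.3), the second term in (1.5) extends to a bounded antisymmetric form on $H^1_\omega$. Thus $\mathfrak a$ is closed and sectorial, and $P_t=e^{-tL}$ is an analytic contraction semigroup on $L^2(\mu)$. Passing to the adjoint replaces $J$ by $-J$. It suffices to prove (G) for the kernel $q_t$ of $P_t$ with respect to $\mu$, since $p_t(x,y)=h(x)q_t(x,y)h^*(y)$.

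### 5.1. The energy identity

Let $u=P_tf$. Suppose $\Phi\in C^2$ has bounded second derivative and $\Phi(0)=\Phi'(0)=0$. The antisymmetric form vanishes on the pair $(u,\Phi'(u))$. For smooth $\Phi$ and $u\in\mathcal D$ this follows from $\operatorname{div}J=0$, and the general case follows by continuity. Hence

$$\frac d{dt}\int\Phi(u)\,d\mu=-\int\Phi''(u)\,\sigma\nabla u\cdot\nabla u\,dx. \tag{5.1}$$

Choose $\Phi$ convex and vanishing exactly on $[0,1]$. Then (5.1) shows that $0\le f\le1$ implies $0\le P_tf\le1$. The same holds for $P_t^*$, so both semigroups are positive and contractive on $L^1(\mu)$ and $L^\infty$.

For bounded $f\in L^2_\omega$, any $\Phi\in C^2$ and $\eta\in\mathcal D$, testing with $\Phi'(u)\eta$ gives

$$\frac d{dt}\int\Phi(u)\eta\,d\mu+\int\eta\,\Phi''(u)\,\sigma\nabla u\cdot\nabla u\,dx=-\int\sigma\nabla\Phi(u)\cdot\nabla\eta\,dx+\langle J,\Phi(u)\nabla\eta\rangle. \tag{5.2}$$

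### 5.2. $L^2$ decay and conservation of mass

We use Davies' method [Da]. Let $\phi$ be smooth and constant outside a compact set, with $|\nabla\phi|\le\lambda$ and $|\nabla^2\phi|\le\lambda^2$. Put $w=e^\phi u$. By (2.2),

$$|\langle J,w^2\nabla\phi\rangle|\lesssim\lambda\|w\|\|\nabla w\|+\lambda^2\|w\|^2.$$

Combine (5.1) and (5.2) with $\Phi(u)=u^2$ and the weight $e^{2\phi}$. Young's inequality gives

$$\frac d{dt}\int w^2d\mu+c_0\|e^\phi\nabla u\|^2\le C\lambda^2\int w^2d\mu. \tag{5.3}$$

Let $E,F$ be bounded sets at distance $d$. For $\lambda\ge1/d$, we can choose such a $\phi$ with $\phi=0$ on $E$ and $\phi\gtrsim\lambda d$ on $F$. Optimizing in $\lambda$ yields

$$\|1_FP_t1_E\|_{2\to2}\lesssim e^{-c_0d^2/t}. \tag{5.4}$$

Taking $\lambda=1$ in (5.3) also shows that, for $f\in\mathcal D$ and $T<\infty$,

$$\int_0^T\big(\|u\|_{\{|x|>R\}}^2+\|\nabla u\|_{\{|x|>R\}}^2\big)dt\le C_{f,T}\,e^{-c_0R}. \tag{5.5}$$

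Now use (5.2) with $\Phi(u)=u$ and a cutoff $\eta$ between $B(0,R)$ and $B(0,2R)$. By (1.2), (5.5) and the polynomial growth of $V(0,R)$, the time integral of the right side tends to zero as $R\to\infty$. Thus $\int P_tf\,d\mu=\int f\,d\mu$. Applying this also to the adjoint gives $P_t1=P_t^*1=1$.

### 5.3. The upper bound

Let $f\ge0$ be bounded, $p\ge2$ and $v=u^{p/2}$. Consider cylinders $Z_r=(t_0-r^2,t_0)\times B_r$ contained in $\{t>0\}$, where the balls $B_r$ are concentric. Put

$$\mathcal E(r)=\sup_{t_0-r^2<t<t_0}\|v\|_{B_r}^2+\iint_{Z_r}|\nabla v|^2\,d\omega\,dt.$$

If $\eta$ is a cutoff between $B_r$ and $B_R$, (2.2) gives

$$|\langle J,v^2\eta\nabla\eta\rangle|\lesssim(R-r)^{-1}\|v\|_{B_R}\|\nabla v\|_{B_R}+(R-r)^{-2}\|v\|_{B_R}^2.$$

Use (5.2) with $\Phi(u)=|u|^p$, the weight $\eta^2$ and a cutoff in time. With $C$ independent of $p$, we get

$$\mathcal E(r)\le\tfrac12\mathcal E(R)+\frac C{(R-r)^2}\iint_{Z_R}v^2\,d\omega\,dt.$$

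The usual iteration lemma [Gi, Chapter V, Lemma 3.1] removes the term $\frac12\mathcal E(R)$.

We now have the standard Caccioppoli inequality for every power of $u$. Together with (W4), it is all that Moser's iteration requires; see [SC, Section 5.2]. Hence

$$\|u(t)\|_{L^\infty(B(x,\sqrt t/2))}^2\lesssim\frac1{t\,V(x,\sqrt t)}\int_0^t\|u(s)\|_{B(x,\sqrt t)}^2\,ds.$$

Tile $\mathbb R^n$ by cubes of diameter $\sqrt t/2$. For two tiles $Q,Q'$, this estimate and (5.4) give

$$\|1_QP_t1_{Q'}\|_{2\to\infty}\lesssim\omega(Q)^{-1/2}e^{-c_0d(Q,Q')^2/t}.$$

The same estimate for $P_t^*$ gives, by duality, the corresponding $L^1\to L^2$ bound for $P_t$. Write $P_{2t}=\sum_{Q''}P_t1_{Q''}P_t$ and sum over the tiles $Q''$. After decreasing $c_0$,

$$\|1_QP_{2t}1_{Q'}\|_{1\to\infty}\lesssim\big(\omega(Q)\omega(Q')\big)^{-1/2}e^{-c_0d(Q,Q')^2/t}.$$

The Dunford–Pettis theorem and doubling give the kernel $q_t$ and the upper bound in (G).

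### 5.4. The lower bound

We follow Nash's argument in the form of [FS]. The hypotheses are invariant under translations and dilations, with $J$ rescaled to $rJ(r\,\cdot)$. We may therefore work near the origin at unit scale.

Let $B=B(0,R)$. Let $f\ge0$ be bounded and supported in $B(0,1)$, with $\int f\,d\mu=\mu(B)$. By conservation of mass and the upper bound, we can fix a structural $R$ such that, for $1/2\le t\le1$,

$$\int_{\frac12B}u\,d\mu\ge\tfrac12\mu(B),\qquad u\lesssim1.$$

Consequently,

$$\mu\big(\tfrac12B\cap\{u\ge\tfrac14\}\big)\gtrsim\mu(B). \tag{5.6}$$

Let $\eta=\zeta^4$, where $\zeta\in\mathcal D(B)$ is radial, nonincreasing and equal to $1$ on $\frac12B$. Then $|\nabla\eta|+|\nabla^2\eta|\lesssim\sqrt\eta$. Put

$$w=\log(u+\varepsilon),\qquad H(t)=\frac{\int w\eta\,d\mu}{\int\eta\,d\mu}.$$

Write $\eta$ as a superposition of indicators of balls between $\frac12B$ and $B$, as in [DK]. Poincaré's inequality on those balls gives

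$$\|\sqrt\eta\,(w-H)\|\lesssim\|\sqrt\eta\,\nabla w\|.$$

Since $\langle J,\nabla\eta\rangle=0$, (1.2) implies

$$|\langle J,w\nabla\eta\rangle|=|\langle J,(w-H)\nabla\eta\rangle|\lesssim\omega(B)^{1/2}\|\sqrt\eta\,\nabla w\|.$$

Thus (5.2) yields

$$H'\ge-C+\frac{c_0}{\mu(B)}\int(w-H)^2\eta\,d\mu.$$

In particular, $H'\ge-C$. By (5.6), we also have $H'\ge-C+c_0H^2$, with a smaller $c_0$, whenever $H\le-3$ and $t\in[1/2,1]$.

If $H(1)$ is below a sufficiently negative structural constant, these two inequalities give $(-1/H)'\ge c_0/2$ throughout $[1/2,1]$. This forces $H(1)\ge-4/c_0$. In either case, $H(1)\ge-C$, uniformly in $\varepsilon$.

The same holds for $P_t^*g$, for any $g$ with the properties of $f$. Jensen's inequality, followed by $\varepsilon\to0$, gives

$$(P_2f,g)_\mu\ge\int P_1f\,P_1^*g\,\eta\,d\mu\gtrsim\mu(B).$$

Hence $q_2\gtrsim1/V(0,1)$ a.e. on $B(0,1)\times B(0,1)$. After rescaling,

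$$q_t(x,y)\gtrsim1/V(x,\sqrt t)\qquad\text{for }|x-y|\le\sqrt t/2.$$

The usual chaining argument along $m\simeq1+|x-y|^2/t$ balls of radius comparable to $\sqrt{t/m}$ gives the lower bound in (G). This completes the proof of Theorem 1.2. ∎

## 6. Lower-order terms

### 6.1. Proof of Theorem 1.3

Let $\mathcal W=H^1_{\omega,\mathrm{loc}}\cap L^\infty_{\mathrm{loc}}$, and let $\mathcal W_c$ consist of its compactly supported elements. For $u,v\in\mathcal W$, one of them in $\mathcal W_c$, set

$$\mathfrak b(u,v)=\int A\nabla u\cdot\nabla v\,dx+\int\big(u\,a\cdot\nabla v+v\,b\cdot\nabla u+cuv\big)\,d\omega.$$

Weak formulations extend from $\mathcal D$ to $\mathcal W_c$ by bounded approximation. For $h,h^*\in\mathcal W$ and $j$ as in (1.6), the product rule gives

$$\mathfrak b(hu,h^*v)=\mathfrak b(h,h^*uv)+\mathfrak c(u,v), \tag{6.1}$$

where

$$\mathfrak c(u,v)=\int hh^*A\nabla u\cdot\nabla v\,dx+\int v\,j\cdot\nabla u\,dx.$$

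Taking $v=1$ shows that $\operatorname{div}j=0$ whenever $\mathcal Bh=\mathcal B^*h^*=0$.

*Sufficiency.* Let $\sigma$ and $D$ be the symmetric and antisymmetric parts of $hh^*A$. Put $J_k=j_k-\sum_i\partial_iD_{ik}$. Since $|D|\lesssim\omega$, the field $J$ belongs to $BMO^{-1}_\omega$, and it is divergence-free. The form (1.5) agrees with $\mathfrak c$ on bounded functions in $H^1_\omega$ when one of them has compact support.

Theorem 1.2 gives a semigroup satisfying (G). For $f\in L^2_\omega\cap L^\infty$, we have $(\lambda+\mathcal L)^{-1}f=hu$ with $u=(\lambda+L)^{-1}(f/h)\in H^1_\omega\cap L^\infty$. Use (6.1) with $v=\phi/h^*$, where $\phi\in\mathcal D$:

$$\mathfrak b(hu,\phi)=\mathfrak a(u,v)=\int(f-\lambda hu)\phi\,d\omega.$$

This is the required equation. The adjoint is treated in the same way.

*Necessity.* Let $h,h^*,L,\mathfrak a$ be given by Theorem 1.2. Choose a nonzero $f\ge0$ in $\mathcal D$, and let $u=(1+L)^{-1}(f/h)$. This function is bounded, belongs to $H^1_\omega$, and is locally bounded below by (G). By hypothesis $hu\in\mathcal W$, so $h\in\mathcal W$. Likewise $h^*\in\mathcal W$.

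For $\phi\in\mathcal D$, set $u_\lambda=\lambda(\lambda+L)^{-1}\phi$. These functions are uniformly bounded and tend to $\phi$ in $L^2_\omega$. Since $\mathfrak a(u_\lambda,u_\lambda-\phi)\le0$, they are bounded in $H^1_\omega$, and so converge weakly there. By hypothesis,

$$\mathfrak a(u_\lambda,g)=\mathfrak b(hu_\lambda,h^*g),\qquad g\in\mathcal D.$$

Letting $\lambda\to\infty$ gives

$$\mathfrak a(\phi,g)=\mathfrak b(h\phi,h^*g),\qquad\phi,g\in\mathcal D. \tag{6.2}$$

Take $\phi=1$ near the support of $g$. Then $\mathfrak b(h,h^*g)=0$, and hence $\mathcal Bh=0$. Similarly, $\mathcal B^*h^*=0$. By (6.1), $\mathfrak c=\mathfrak a$ on $\mathcal D\times\mathcal D$. The choice of test function used in (4.2) now proves (1.6).

*Uniqueness.* Let $u$ be a bounded weak solution of $\mathcal Bu=0$, and put $v=u/h$. By (6.1), $\mathfrak c(v,g)=0$ for all $g\in\mathcal W_c$. In this paragraph, constants may depend on $\|v\|_\infty$.

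Let $\eta$ be a cutoff between $B(0,R)$ and $B(0,2R)$, with $R\ge1$. Test with $\eta^2v$, and estimate $\langle j,v^2\eta\nabla\eta\rangle$ by (1.2). This gives $\|\nabla v\|_{B(0,R)}^2\lesssim V(0,2R)$.

For $f\in\mathcal D$ and $w=P_t^*f$, we have

$$-\frac d{dt}\int\eta vw\,d\mu=\mathfrak c(\eta v,w)-\mathfrak c(v,\eta w)=\int hh^*\big(vA\nabla\eta\cdot\nabla w-wA\nabla v\cdot\nabla\eta\big)dx+\int vw\,j\cdot\nabla\eta\,dx.$$

By (2.2), the right side is bounded by a power of $R$ times the $H^1_\omega$ norm of $w$ on $\{|x|>R/2\}$. Integrate in time and apply (5.5) to $P_t^*$. Letting $R\to\infty$ gives $P_tv=v$.

The lower Gaussian bound now implies, for a.e. $x\in B(0,\sqrt t)$,

$$v(x)-\operatorname{ess\,inf}v\gtrsim\frac1{\mu(B(0,\sqrt t))}\int_{B(0,\sqrt t)}(v-\operatorname{ess\,inf}v)\,d\mu.$$

Thus the averages of $v$ over large balls tend to $\operatorname{ess\,inf}v$. The same argument for $-v$ shows that they tend to $\operatorname{ess\,sup}v$. Hence $v$ is constant.

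The adjoint equation is handled identically. So $h$ and $h^*$ are unique up to constant factors, and (6.2) determines $\mathcal L$.

Finally, if $a=0$, $c=0$ and $\operatorname{div}(\omega b)=0$, constants solve both equations. Then $h$ and $h^*$ are constant, and $j$ is a positive multiple of $\omega b$. ∎

### 6.2. Proof of Theorem 1.4

For 1 ⇒ 2, apply Theorem 1.2 with $h=h^*=1$, splitting $A$ as in Section 6.1. Schur's test gives 2 ⇒ 3.

Assume 3. The computations in Sections 5.1 and 5.2 show that $e^{-t\mathcal B}$ is positive and satisfies (H1). For this qualitative conclusion, the drift terms are estimated directly by $\|b\|_\infty$. Since $\operatorname{div}(\omega b)=0$, ellipticity gives (H3). Proposition 3.1 therefore yields

$$|\mathfrak b(f,g)|\lesssim\|\nabla f\|\|\nabla g\|,\qquad f,g\in H^1_\omega,$$

with a constant independent of $\|b\|_\infty$. The argument for (4.2) gives 1.

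Now let $\omega=1$. Integrating (G) gives 4 and, for $n\ge3$, also 5. For the converses, recall that $p_t$ is the transition density of a continuous strong Markov process $X_t$, by the Nash–Aronson theory. Let $\tau_r$ be its exit time from $B(X_0,r)$. We claim that either condition gives structural $K_1$ and $\varepsilon>0$ such that

$$\mathbb P_x(\tau_r\le t)\le1-\varepsilon\qquad\text{when }r=K_1\sqrt t. \tag{6.3}$$

Under 4, the strong Markov property gives

$$\mathbb P_x(\tau_r\le t)\le2\sup_{y,\ s\le t}\mathbb P_y(|X_s-y|\ge r/2)\le4K\sqrt t/r.$$

Under 5, the expected exit time from $B(x,r)$ is $\lesssim r^2$ from every starting point. The Green function of this ball is $G(x,y)-\mathbb E_xG(X_{\tau_r},y)$, where $G$ is the global Green function. It is $\gtrsim|x-y|^{2-n}$ when $|x-y|\le\delta r$, for a small structural $\delta$. Hence

$$r^2\lesssim\mathbb E_x\tau_r\le t+Cr^2\,\mathbb P_x(\tau_r>t).$$

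This proves (6.3) in both cases.

Iterating (6.3) at successive exit times gives $\mathbb P_x(\tau_{kr}\le t)\le(1-\varepsilon)^k$. This is an exponential off-diagonal bound on $L^\infty$. Interpolation with contractivity on $L^1$ gives 3. ∎

### 6.3. Remarks

**Remark 6.1** (The critical class of [B1]). Suppose that

$$\int(|a|^2+|b|^2+|c|)\phi^2\,d\omega\lesssim\|\nabla\phi\|^2,\qquad\phi\in\mathcal D.$$

This holds for time-independent coefficients in the critical class of [B1, Theorem 1.1]. Testing the equations for $h$ and $h^*$ with $\phi^2h$ and $\phi^2h^*$ gives $\|\phi\nabla h\|+\|\phi\nabla h^*\|\lesssim\|\nabla\phi\|$. Hence (1.6) is automatic, and a Gaussian fundamental solution exists exactly when $h$ and $h^*$ do.

If $\mathfrak b$ is also coercive, as it is under the smallness assumption of [B1], this solution is the variational one. Indeed, testing the resolvent equation with $\eta^2u$ and letting the cutoff $\eta$ tend to $1$ shows that $u\in H^1_\omega$.

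**Remark 6.2** (A drift that fails the criterion). In the plane, let

$$\psi(x)=\sum_{k\ge1}\sin(2^{-k}x_1)\sin(2^{-k}x_2),\qquad b=\nabla^\perp\psi.$$

The drift is smooth, bounded and divergence-free, and each scale contributes a bounded amount to $\psi$. However, the variance of $\psi$ on $[0,2^{m+1}\pi]^2$ grows linearly in $m$, so $\psi\notin BMO$. By Theorem 1.4, for $\omega=1$ and every real elliptic $A$,

$$\sup_{x,\ t>0}t^{-1/2}\,\mathbb E_x|X_t-x|=\infty.$$

**Remark 6.3** (Time dependence). Let $\omega=1$, $A=I$ and $b(t)=(\cos t)e_1$. The fundamental solution is the heat kernel translated by $(\sin t-\sin s)e_1$. Since $|\sin t-\sin s|\le2|t-s|^{1/2}$, it has two-sided Gaussian bounds. Yet a nonzero constant vector does not belong to $BMO^{-1}$. Thus no condition of this kind is necessary at each fixed time in the non-autonomous setting.
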